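\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{On the spin-wave exponent of the two-component $\Phi^4_2$ field theory at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Abstract: We study the Gibbs measure of the planar Ginzburg--Landau energy without an ultraviolet cutoff, that is, the two-component $\Phi^4_2$ theory. At large inverse temperature $\beta$ we bound its two-point function above and below by powers of the distance with exponent $(1+o(1))/(2\pi\beta)$. The theory thus has a Berezinskii--Kosterlitz--Thouless phase, with the exponent predicted by Berezinskii. The main obstacle is that the field is a distribution and has no pointwise modulus or phase. The lower bound is proved by perforating the plane and estimating the phases of the resulting cells. The upper bound rests on a renormalized bound for a Fisher information.

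\section{Introduction}

A superfluid film is described by a complex order parameter $\phi$ on the plane. In thermal equilibrium $\phi$ is random, with formal density $e^{-S(\phi)}$, where
\begin{equation}\label{action}
S(\phi)=\int \frac12|\nabla\phi|^2+\frac1{4\beta}\wick{(|\phi|^2-\beta)^2}.
\end{equation}
This is $\beta$ times the Ginzburg--Landau energy of $\phi/\sqrt\beta$. The colons denote Wick ordering, which is needed because $\phi$ is a distribution. The resulting measure is the two-component $\Phi^4_2$ theory \cite{Simon}. It also arises as a limit of the interacting planar Bose gas \cite{FKSS}.

Berezinskii \cite{Ber} and Kosterlitz and Thouless \cite{KT} predicted that vortices in such systems are bound in neutral pairs at low temperature. If one neglects them and writes $\phi=\sqrt\beta e^{i\theta}$ with a Gaussian phase, one arrives at the \emph{spin-wave law}
\begin{equation}\label{law}
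\langle\phi(0)\overline{\phi(x)}\rangle\approx|x|^{-1/(2\pi\beta)}.
\end{equation}
In particular, the theory should have no mass gap.

For lattice spins with values in $\mathbb S^1$ much is known. The upper bound in \eqref{law} was obtained in \cite{MS}, and a power-law lower bound in \cite{FS}. Other proofs of the transition were given in \cite{EL,AHPS}, and the exponent $1/4$ at the critical point is the subject of the recent preprint \cite{OAI}. For the two-component $\phi^4$ model on a fixed lattice, the transition was deduced in \cite{DG} from Wells' inequality.

These results give no control as the lattice spacing $\eps$ tends to zero. The constant in Wells' inequality depends on the single-site measure, and the argument of \cite{MS} involves the unrenormalized $|\phi|^2$, which diverges like $|\log\eps|$. In the continuum it is known that the symmetry is not broken \cite{Col,KLS} and that there is a mass gap at weak coupling \cite{BFS}. Phase transitions were established for the one-component theory in \cite{GJS} and in three dimensions in \cite{FSS}. A low temperature expansion in a fixed volume was derived in \cite{GST}. We are not aware of a published proof that the planar two-component theory is massless for any parameter value, or of either half of \eqref{law} for it. Here we prove both halves.

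Our lower bound starts from the inequality of \cite{Gin,MMP}, by which a gauge field can only decrease correlations. In dimension three and higher, a random gauge field was used in this way in \cite{KK} and, on the Nishimori line \cite{Nis}, in \cite{GS}. The latter work builds on the Bayesian point of view of \cite{AMMSS}, which we also adopt. In two dimensions the estimation problem is critical and vortices must be identified explicitly. We do this by a hierarchical procedure in the spirit of the error-correcting schemes of \cite{Gac,BH}. Ultraviolet estimates are obtained by a variational bound, as in \cite{BG}.

Section \ref{s:main} states the results and Section \ref{s:gauss} collects Gaussian estimates. The upper bound is proved in Section \ref{s:upper}. In Section \ref{s:cell} we perforate the plane and analyze a single cell. Section \ref{s:noise} turns the array of cells into an estimation problem for $\mathbb S^1$-valued phases, and Section \ref{s:vortex} removes the vortices from it. The lower bound is completed in Section \ref{s:lower}.

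\section{Main results}\label{s:main}

We work on $\eps\Z^2$ with $\eps=1/n$. The symbol $\int$ means $\eps^2\sum$, $\nabla$ is the difference quotient, and $D=-\Delta$ is the lattice Laplacian. Let $G$ be the kernel of $(D+1)^{-1}$. Wick powers are always taken with variance $G(0)=\frac1{2\pi}\log n+O(1)$ for each real component. We write $\langle\cdot\rangle_\Omega$ for the probability measure proportional to $e^{-S}d\phi$. Here $\Omega$ is either a square centered at the origin, outside which $\phi=0$, or a torus whose side is a multiple of $8$. A \emph{unit square} is an integer translate of $Q_0=[0,1)^2$, and $\phi(Q)=\int_Q\phi$.

\begin{theorem}\label{main}
For every $s\in(0,1)$ there is $\beta_0$ with the following property. For each $\beta\ge\beta_0$ there are $c,C,n_0>0$ such that
\begin{equation}\label{mainbound}
c\,|x|^{-\frac{1+s}{2\pi\beta}}\le\big\langle\phi(Q_0)\overline{\phi(Q_0+x)}\big\rangle_\Omega\le C\,|x|^{-\frac{1-s}{2\pi\beta}}
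\end{equation}
for all $n\ge n_0$, all $x\in\Z^2$ with $|x|\ge C$, and all sufficiently large $\Omega$. The required size of $\Omega$ does not depend on $n$.
\end{theorem}

\begin{corollary}
For $\beta\ge\beta_0$, every limit of the two-point functions as $\eps\to0$ and $\Omega\uparrow\mathbb R^2$, taken in either order, satisfies \eqref{mainbound}. Hence the continuum theory has infinite susceptibility, no mass gap and no long-range order.
\end{corollary}

\begin{remark}
In a Euclidean invariant, reflection positive limit the two-point function is radially decreasing, by the K\"all\'en--Lehmann representation. The bounds then hold pointwise for large $|x|$.
\end{remark}

\begin{remark}
The interaction $\lambda\wick{(|\phi|^2-a)^2}$, Wick ordered at mass $m$, rescales in the continuum to \eqref{action} when $\beta=a+\frac1\pi\log(4\lambda\beta/m^2)$. So for any $\lambda$ and $m$ the corollary applies to all large $a$, with $\beta/a\to1$. We do not prove that an exact exponent exists at fixed $\beta$.
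\end{remark}

We use the following form of the inequalities of \cite{Gin,MMP}. Its proof is recalled in the Appendix.

\begin{lemma}\label{ginibre}
Modify the measure $\langle\cdot\rangle_\Omega$ by setting $\phi=0$ on some sites, adding $\sum_x m_x|\phi_x|^2$ with $m_x\ge0$ to $S$, and replacing each coupling $\mathrm{Re}(\phi_x\bar\phi_y)$ by $\mathrm{Re}(e^{iA_{xy}}\phi_x\bar\phi_y)$ with $A_{xy}$ real. The new measure satisfies $|\langle\phi_x\bar\phi_y\rangle'|\le\langle\phi_x\bar\phi_y\rangle_\Omega$ for all sites $x,y$.
\end{lemma}

It therefore suffices to prove the upper bound on a torus, and the lower bound on a perforated domain of our choice with a random gauge field $A$. For the latter we construct a function of $A$ that predicts the relative phase of $\phi(Q_0)$ and $\phi(Q_0+x)$.

We may assume that $s$ is small and prove \eqref{mainbound} with $O(s)$ in place of $s$, where $O(s)$ denotes an absolute multiple of $s$. Unless stated otherwise, constants $c,C$ may depend on $s$ and on parameters already chosen, but not on $n$ or $\beta$. The integer $n$ is always large, and $o(1)$ refers to $\beta\to\infty$, uniformly in $n$.

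\section{Gaussian estimates}\label{s:gauss}

Let $\chi$ be a Gaussian vector with density proportional to $e^{-q(\chi)/2}$ on a finite-dimensional space. For measurable $F$ with values in $[-\infty,\infty)$,
\begin{equation}\label{var}
\log\E e^{F(\chi)}\le\E\sup_h\big[F(\chi+h)-\tfrac12q(h)\big].
\end{equation}
Indeed, by truncation we may assume that $F$ is bounded. The left side is then the mean of $F$ under the measure tilted by $e^F$, minus the relative entropy of that measure. By Talagrand's inequality \cite{Tal}, the tilted measure is the law of some $\chi+h$ with $\E q(h)/2$ at most this entropy.

On a square $Q$ define
\begin{gather*}
\|g\|_{(p)}=\|g\|_{L^p(Q)}+\sup_y|y|^{-1/6}\|g(\cdot+y)-g\|_{L^p(Q\cap(Q-y))},\\
\|Y\|_*=\sup_{\|g\|_{(1)}\le1}\Big|\int_QYg\Big|,\qquad
\En_Q(h)=\|h\|_{H^1(Q)}^2+\beta^{-1}\|h\|_{L^4(Q)}^4.
\end{gather*}

\begin{lemma}\label{wick}
Let $Q$ be a unit square, $a$ a function on it with $|a|\le C$, and $d(x)=\eps+\dist(x,\partial Q)$. Let $\chi^1,\chi^2$ be independent centered Gaussian fields whose covariances on $Q$ are at most $CG$ as quadratic forms. Suppose that
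\begin{equation}\label{diag}
|\Var\chi^j(x)-G(0)|\le C\log(2/d(x))\quad\text{wherever }a(x)\neq0.
\end{equation}
If $Y$ is $a$ times a Wick monomial in $\chi$ of degree at most four, then $\|Y\|_*$ has bounded moments of all orders.
\end{lemma}

\begin{proof}
Reorder the monomial with respect to the true variances. The new coefficients are bounded by powers of $\log(2/d)$. By the Schur product theorem, a reordered monomial of degree $j$ has covariance at most $CG(x-y)^j$ as a form. Hence the average of $Y$ over a lattice rectangle with sides comparable to $2^{-k}$ has $L^2$ norm at most $C(1+k)^C$. By hypercontractivity the same holds in every $L^p$.

Let $E_k$ be the averaging over the $k$th dyadic partition of $Q$. Then $\|E_kY\|_\infty$ has $L^p$ norm at most $C_p4^{k/p}(1+k)^C$, while $\|E_{k+1}g-E_kg\|_1\le C2^{-k/6}\|g\|_{(1)}$. Take $p>12$ and sum over $k$.
\end{proof}

Interpolation gives $\|h\|_{(3)}\le C\|h\|_4^{5/6}\|h\|_{H^1}^{1/6}\le C\min(\En_Q^{1/2},\beta^{5/24}\En_Q^{7/24})$. So H\"older's inequality shows that, for $2\le j\le4$, $0\le k<j$ and $\|h_i\|_{(3)}\le C\|h\|_{(3)}$,
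\begin{equation}\label{absorb}
\beta^{1-j/2}\Big|\int_QYh_1\cdots h_k\Big|\le C\|Y\|_*(1+\En_Q(h))^{7/8}.
\end{equation}
The superscript $\mathrm{cl}$ will mean that Wick ordering is omitted. When a Wick polynomial is expanded at $\chi+h$, inequality \eqref{absorb} controls all terms except its classical value at $h$.

We also need a parametrix. For $100\eps\le r\le1$, take the lattice fundamental solution of $D$, normalized to be $O(1)$ on $|x|=r$, and cut it off smoothly at scale $r$. This gives even functions $k_r,\varrho_r$, supported in $|x|\le2r$, with
\begin{equation}\label{param}
Dk_r=\delta_0-\varrho_r,\quad\int\varrho_r=1,\quad|\nabla^j\varrho_r|\le C_jr^{-2-j},\quad|\nabla^{j+1}k_r|\le C_j(|x|+\eps)^{-j-1}
\end{equation}
for $j\ge0$, and $k_r(0)=\frac1{2\pi}\log(r/\eps)+O(1)$.

\section{Upper bound}\label{s:upper}

In this section $\Omega$ is a torus. Fix a smooth function $a_0$, equal to $1$ near $[0,1]$ and to $0$ near $[2,\infty)$, such that $a(x)=a_0(|x|/R)$ has Dirichlet integral less than $(1+s)2\pi/\log2$. The rotation $\phi\mapsto e^{ita}\phi$ has a Fisher information that diverges as $\eps\to0$, so we correct its action on short wavelengths. For small $r$ set
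\[
E=[D,a],\qquad\mathcal D=-\tfrac12k_rE,\qquad\mathcal K=a+\mathcal D,
\]
where $k_r$ and $\varrho_r$ act by convolution. Since $E^T=-E$, \eqref{param} gives
\[
N:=D\mathcal K-\mathcal K^TD=\tfrac12(\varrho_rE+E\varrho_r),
\]
an operator with a smooth kernel. Let $X$ be the derivative along the flow $\phi\mapsto e^{it\mathcal K}\phi$. The polynomial $V(\phi)=\frac1{4\beta}\wick{(|\phi|^2-\beta)^2}$ is rotation invariant, so $XS=\frac i2\int\bar\phi N\phi+\int V'(\phi)\cdot i\mathcal D\phi$. Differentiating again, we get $X^2S=\int\mathcal O$ with
\begin{gather*}
\mathcal O=\mathrm{Re}(\bar\phi B\phi)+V''(\phi)(i\mathcal D\phi,i\mathcal D\phi)-V'(\phi)\cdot\mathcal D'\phi,\\
B=\tfrac12([a,N]+\mathcal D^TN-N\mathcal D),\qquad\mathcal D'=[\mathcal D,a]+\mathcal D^2.
\end{gather*}
For a unit square $Q$ put $\mathcal O_Q=R^2\int_Q\mathcal O$ and $b_Q=R^2\int_Q|\nabla a|^2$. For small $r$, $\mathcal O_Q$ depends only on the field in the concentric square $Q^+$ of side $3$.

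\begin{lemma}\label{expmom}
There are $t,r>0$ such that, for $R$ and $\beta$ large and any family of unit squares,
\[
\Big\langle\exp\Big(t\sum\mathcal O_Q\Big)\Big\rangle\le\exp\Big(t\beta\sum(b_Q+s)\Big).
\]
Moreover, $\langle e^{t|\phi(Q)|^2}\rangle\le e^{C\beta}$.
\end{lemma}

\begin{proof}
Here $C$ does not depend on $r$ or $t$. By \eqref{param}, the operators $R\mathcal D$ and $R^2\mathcal D'$ have norm at most $Cr$ on each $L^p$. The kernel of $B$ has range $Cr$, and $\int|B(x,y)|dy\le CR^{-2}$. For affine $a$ one computes $B1=-\frac12Na=|\nabla a|^2$. Taylor expansion of our $a$ therefore gives $B1=|\nabla a|^2+O_r(R^{-3})$. For $R\ge R_0(r)$ it follows that
\begin{equation}\label{Ocl}
\mathcal O_Q^{\mathrm{cl}}(h)\le b_Q\int_Q|h|^2+Cr\,\En_{Q^+}(h).
\end{equation}

Let $\chi$ be the free field on $\Omega$ with $q=\|\cdot\|_{H^1}^2$. It satisfies the hypotheses of Lemma \ref{wick}. Each of $R\mathcal D$, $R^2[\mathcal D,a]$ and $R^2B$ has a kernel $T(x,x+z)=\tau(x,z)$ with
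\[
|\tau|+|\nabla_x\tau|\le C_r(|z|+\eps)^{-1},\qquad|\nabla_z\tau|\le C_r(|z|+\eps)^{-2}.
\]
These operators, and $R^2\mathcal D^2$, are thus bounded from $Q^+$ to $Q$ in the norm $\|\cdot\|_{(3)}$. Moreover, $x\mapsto T(x,\cdot)$ is $\frac12$-H\"older with values in $L^{4/3}$, and $\Var\int\chi^j g\le C\|g\|_{4/3}^2$. By Kolmogorov's criterion $\|T\chi\|_{(\infty)}$ has bounded moments, so factors $T\chi$ may be included in $Y$ in \eqref{absorb}. With $U=S-q/2$ we obtain
\begin{align*}
\mathcal O_Q(\chi+h)&\le\mathcal O_Q^{\mathrm{cl}}(h)+K_Q(1+\En_{Q^+}(h))^{7/8},\\
|U(\chi+h)-U^{\mathrm{cl}}(h)|&\le\sum_QK_Q(1+\En_Q(h))^{7/8},
\end{align*}
where the moments of $K_Q=K_Q(\chi)$ are bounded in terms of $r$.

Split the squares into the $16$ classes modulo $4\Z^2$ and use H\"older's inequality. In one class the squares $Q^+$ lie in distinct blocks of a tiling by $4\times4$ blocks. The measure is reflection positive, so the chessboard estimate \cite{FILS} applies: the mean of a product of nonnegative block functions $F_i$ is at most $\prod_i\langle\prod_\vartheta\vartheta F_i\rangle^{1/\mathcal N}$. Here $\vartheta F$ runs over the reflected copies of $F$ in all $\mathcal N$ blocks. We must therefore bound
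\[
\frac1{\mathcal N}\log\frac{\E\exp(-U+16t\sum_\vartheta\vartheta\mathcal O_Q)}{\E\exp(-U)}.
\]
Shifting $\chi$ by the constant $\sqrt\beta$ and using Jensen's inequality shows that the denominator is at least $\exp(-C_r\beta^{7/8}\mathcal N)$. To the numerator apply \eqref{var}, noting that $U^{\mathrm{cl}}+q/2=S^{\mathrm{cl}}$. On each block,
\[
\En\le C(S^{\mathrm{cl}}+\beta),\qquad16tb_Q\int_Q|h|^2\le16tb_Q\beta+\tfrac12S^{\mathrm{cl}}+Ct^2\beta.
\]
If $tr$ is small, \eqref{Ocl} and Young's inequality show that $-S^{\mathrm{cl}}$ absorbs all terms containing $h$. The result is the bound $16t\beta(b_Q+Ct+Cr)+C_r\beta^{7/8}$. Choose $t$ and $r$ small, and then $\beta$ large. The last assertion follows in the same way, with $|\phi(Q)|^2$ in place of $\mathcal O_Q$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Around each of the points $0$ and $x$, take the sets of sites at distance in $[2^j,2^j+\eps)$, for $R_0\le2^j\le|x|/8$. We call them circles. Let $\mathcal F$ be generated by the restrictions of $\phi$ to the circles, each taken modulo a constant rotation. Given $\mathcal F$, one phase per circle remains. By the Markov property and rotation invariance, the phase increments across the annuli and across the outer region are conditionally independent. Let $\theta$ be the increment across an annulus, and put $\mu=|\langle e^{i\theta}\mid\mathcal F\rangle|$. By the moment bound on $\phi(Q)$,
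\begin{equation}\label{prodmu}
\big\langle\phi(Q_0)\overline{\phi(Q_0+x)}\big\rangle\le C(\beta)\Big\langle\prod_{\text{annuli}}\mu^2\Big\rangle^{1/2}.
\end{equation}

For the annulus with inner radius $R=2^j$, use the flow $e^{it\mathcal K}$ with the same center. It preserves Lebesgue measure. It rotates each circle rigidly, so it fixes $\mathcal F$, and it moves $\theta$ at unit speed. Integration by parts gives
\[
\langle g'(\theta)\mid\mathcal F\rangle=\langle g(\theta)XS\mid\mathcal F\rangle,\qquad I:=\langle(XS)^2\mid\mathcal F\rangle=\langle X^2S\mid\mathcal F\rangle.
\]
Take $g=\sin(\theta-\theta_0)$, where $\theta_0$ is the argument of $\langle e^{i\theta}\mid\mathcal F\rangle$. Then $\mu^2\le(1-\mu^2)I$, that is, $\mu^2\le(1+1/I)^{-1}$.

At most $25R^2$ unit squares contribute to $X^2S$. Lemma \ref{expmom} and the conditional Jensen inequality give $I\le I_*=(1+O(s))2\pi\beta/\log2$, except with probability $e^{-c4^j}$. Decompose according to the largest $j$ at which this fails. There are two annuli per dyadic scale, so the right side of \eqref{prodmu} is at most $C(\beta)(1+1/I_*)^{-\log_2|x|}$. This is the required bound for large $\beta$.
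\end{proof}

\section{The perforated domain}\label{s:cell}

The domain consists of large squares, each joined to each of its neighbors by $M$ long parallel channels. Because the channels are long, they transmit little besides a phase. Because they fill almost the whole side of a square, little stiffness is lost.

We choose large integers $W$, $b$, $\ell$ in this order, and set $M=2\ell^2$ and $P=Mb+2W+2\ell$. Let $r_W(t)$ be $0$ for $t\le0$, $\sin^2(\pi t/2W)$ on $[0,W]$, and $1$ for $t\ge W$. For a large integer $N$ define
\begin{gather*}
\sigma(t)=\sum_{|j|\le N}r_W(\dist(t-jP,b\Z))\,\mathbf 1_{|t-jP|\le Mb/2},\\
p(t)=\sum_{|j|\le N}r_W(\tfrac12Mb+W-|t-jP|),\qquad p_N(t)=r_W(NP+\tfrac12Mb+W-|t|),\\
f(x_1,x_2)=\sigma(x_2)p_N(x_1)+(p-\sigma)(x_2)\,p(x_1)+(p_N-p)(x_2)\,\sigma(x_1).
\end{gather*}
Then $\sigma\le p\le p_N$, and $f$ is symmetric in $x_1,x_2$ with values in $[0,1]$. Our domain is $\{f>0\}$. The \emph{cells} are the squares of side $P$ centered at $Pu$, for $u\in[-N,N]^2\cap\Z^2$. Each has a central \emph{core} of side $Mb$, where $f=1$. A side shared by two cells is crossed by $M$ channels of width $b$, in which $f=\sigma(x_2)$ or $f=\sigma(x_1)$. They extend a distance $\ell$ into both cells. No constant below depends on $N$.

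In each variable, $f$ is a nonnegative combination of $\sigma$, $p$ and $p_N$. Therefore, on $\{f>0\}$,
\begin{equation}\label{Df}
Df/f\le4\pi^2/W^2,\qquad|Df/f|\le C/d^2,
\end{equation}
with $d$ as in Lemma \ref{wick}. Take $4\pi^2/W^2\le s$, put $v^2=(1-s)\beta$, and use the action
\begin{equation}\label{Sf}
S_f(\phi)=\tfrac12q_0(\phi)+\frac1{4\beta}\int_{f>0}\wick{(|\phi|^2-v^2f^2)^2},\qquad
q_0(\phi)=\sum_{\text{edges }xy}f_xf_y\Big|\frac{\phi_x}{f_x}-\frac{\phi_y}{f_y}\Big|^2.
\end{equation}
This is the substitution of \cite{LM}. Summation by parts gives $q_0(\phi)=\int|\nabla\phi|^2-(Df/f)|\phi|^2$. Up to a constant, $S_f$ thus differs from $S$ by $\frac12\int(1-(1-s)f^2-Df/f)|\phi|^2$. The coefficient is nonnegative, so Lemma \ref{ginibre} applies.

We split $S_f$ among the cells, giving weight $\frac12$ to the sites and edges that lie on their boundaries. For the rest of this section we fix a cell and a unit square $Q$ in its core. An \emph{interface} is the intersection of a channel with the boundary of the cell. Let $\psi_i$ be the field on the $i$th interface. Define
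\begin{equation}\label{T}
T(\psi)=\int_{\mathrm{Im}\,\phi(Q)=0,\ \phi(Q)>0}\big(\phi(Q)/v\big)^{j}e^{-S_f(\phi)}\,d\phi,\qquad j\in\{1,2\},
\end{equation}
where we integrate over the interior sites. Polar coordinates for $\phi(Q)$ show that, for $j=1$, the weight of the cell is a constant times $\int T(e^{-i\vartheta}\psi)d\vartheta$, with $\vartheta=\arg\phi(Q)$. The case $j=2$ will account for an inserted field.

Let $\nu\ge b-2W$ be the squared one-dimensional $L^2$ norm of $\sigma$ across one channel. Put $e=\sigma/\sqrt\nu$ and $\bar v=v\sqrt\nu$. We introduce polar coordinates
\begin{equation}\label{polar}
\psi_i=e^{i\theta_i}\big((\bar v+\rho_i)e+\psi_i'\big),\qquad\psi_i'\perp e,\qquad t_i=\bar v\theta_i,\qquad y_i=(\rho_i,\psi_i'),
\end{equation}
with $\theta_i\in(-\pi,\pi]$ and $\rho_i>-\bar v$. Let $\widetilde T(t,y)=T(\psi)\prod_i(1+\rho_i/\bar v)^{1/2}$, extended by zero. The map $T\mapsto\widetilde T$ is an isometry of $L^2$ spaces. For a cell with four neighbors, let $\bar\theta_{\rm right}$ be the mean of the $\theta_i$ on its right side, and similarly for the other sides. Put
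\[
H_1=v(\bar\theta_{\rm right}-\bar\theta_{\rm left}),\qquad H_2=v(\bar\theta_{\rm top}-\bar\theta_{\rm bottom}).
\]

\begin{proposition}\label{cell}
Let $\delta\in(0,s)$. If $b$, then $\ell$, and then $\beta$ are large, the following holds. There is a positive function $\alpha(y_i)$, the same for all interfaces and invariant under complex conjugation, with $\int\alpha^2=1$. For each cell there is $c_0>0$ such that the functions
\[
[g](y)=\frac{\int g(t)\widetilde T(t,y)\,dt}{c_0\prod_i\alpha(y_i)}
\]
satisfy, in the norm of $L^2(\prod_i\alpha(y_i)^2dy_i)$,
\begin{equation}\label{cellbounds}
\|[1]-1\|\le\delta,\qquad\|[\,|t|^m]\|\le C_m\quad(m\le100).
\end{equation}
If the cell has four neighbors and $H=c_1H_1+c_2H_2$ with $c_1^2+c_2^2=1$, then
\begin{equation}\label{cellvar}
\|[H]\|\le\delta,\qquad\|[H^2]\|\le1+O(s).
\end{equation}
\end{proposition}

\begin{proof}
Write $\phi=vf+\chi$ with $\chi=\chi^1+i\chi^2$ and $\chi^2(Q)=0$. Up to a constant, $S_f=q(\chi)/2+U(\chi)$, where
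\[
q(\chi)=q_0(\chi)+2(1-s)\int f^2(\chi^1)^2,\qquad U(\chi)=\int_{f>0}\frac{vf}{\beta}\wick{\chi^1|\chi|^2}+\frac1{4\beta}\wick{|\chi|^4}.
\]
Let $T^G$ be the integral of $e^{-q/2}$ over the interior sites. It is proportional to $e^{-\Lambda/2}$, where $\Lambda$ is the minimum of $q$ for given boundary values of $\chi$. Divide $T$ and $T^G$ by the same constant, so that $\|T^G\|_2=1$.

\emph{Step 1. Coercivity.} For $h$ supported in $\{f>0\}$,
\begin{equation}\label{coer}
q_0(h)+|h(Q)|^2\ge c\|h\|_{H^1}^2.
\end{equation}
Indeed, $q_0(h)\ge\|\nabla h\|_2^2-\|h\|_2^2$ by \eqref{Df}. If \eqref{coer} failed along a sequence $n\to\infty$, Rellich's theorem would give a nonzero limit $h$ with $h(Q)=0$ and with $h/f$ locally constant on the connected set $\{f>0\}$. This is impossible.

Now let $\phi=vf+h$ with $z=\phi(Q)$ real, and write $\phi=zf+g$. By \eqref{coer}, $\|g\|_{H^1}^2\le CS_f^{\rm cl}(\phi)$. On $Q$ we have $\big||\phi|-v\big|\le\big||\phi|^2-v^2\big|/v$, so $(|z|-v)^2\le CS_f^{\rm cl}(\phi)$. Using also $|h|^2=|\phi|^2-v^2f^2-2vfh^1$ and $q_0(h)=q_0(\phi)$, we obtain
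\begin{equation}\label{coer2}
\En(h)+q(h)\le C\big(S_f^{\rm cl}(vf+h)+z_-^2\big),\qquad z_-=\max(-z,0),
\end{equation}
where $\En$ is taken over the cell.

\emph{Step 2. Laplace asymptotics.} Let $(\chi,\chi')$ be the Gaussian pair with form $q(\chi)+q(\chi')$ and equal boundary values. Its covariance is dominated as in Lemma \ref{wick}, by \eqref{coer} and extension by reflection.

We check \eqref{diag} at a site $x$. We may assume $d\ge1000\eps$, since otherwise the covariance bound suffices. Near $x$ the operator of $q$ is $D+V$ with $|V|\le C/d^2$. Put $k=k_{d/8}(\cdot-x)$. Then $\delta_x=(D+V)k+g$, where $g$ is supported within distance $d$ of $x$ and $\|g\|_2\le C/d$. Hence
\[
\Var\chi^j(x)=k(x)+\int kg+\Var\int\chi^jg=G(0)+O(\log(2/d)).
\]
For the component $\chi^2$ inside $Q$, first subtract from $k$ a multiple of a fixed smooth bump to make $k(Q)=0$. This changes the terms by $O(1)$.

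Let $J(\chi)=(1+\chi^1(Q)/v)_+^je^{-U(\chi)}$, and let $\omega$ be a power of $1+\sum_i|\langle e,\psi_i\rangle-\bar v|$. Then
\[
\|\omega(T-T^G)\|_2^2=\E\big[\omega^2(J(\chi)-1)(J(\chi')-1)\big].
\]
By Lemma \ref{wick}, $J\to1$ in probability. To obtain uniform integrability, apply \eqref{var} to $-\gamma U(\chi)$ restricted to $\chi^1(Q)>-v$, and also to the sum of this function and its copy in $\chi'$. At $\chi+h$ the restriction gives $z_-\le|\chi^1(Q)|$. By \eqref{coer2}, for $\gamma>1$ close to $1$,
\[
-\gamma U^{\rm cl}(h)-\tfrac12q(h)=-\gamma S_f^{\rm cl}(vf+h)+\tfrac{\gamma-1}2q(h)\le-c\En(h)+C|\chi^1(Q)|^2.
\]
The remaining terms are absorbed by \eqref{absorb}. Polynomial factors have bounded Gaussian moments. So $\omega^2J(\chi)$ and $\omega^2J(\chi)J(\chi')$ are bounded in some $L^{\gamma'}$ with $\gamma'>1$, and
\begin{equation}\label{laplace}
\|\omega(T-T^G)\|_2=o(1).
\end{equation}

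\emph{Step 3. The Gaussian weight.} In a channel, $q$ separates variables. The transverse operator for $\chi^2$ has the null vector $e$. All other transverse eigenvalues, for both components, satisfy $\lambda_k\ge ck^2$ with $c=c(W,b)$. This follows from the one-dimensional versions of \eqref{Df} and \eqref{coer}. Define $\omega_k\ge ck$ by $\cosh\eps\omega_k=1+\eps^2\lambda_k/2$, and put $\hat\omega_k=\eps^{-1}\sinh\eps\omega_k$.

Discarding the energy outside the channels bounds $\Lambda$ below by a diagonal form $\Lambda^N$. Requiring the field to vanish at the inner ends of the channels bounds it above by a diagonal form $\Lambda^D$. Their entries are $\hat\omega_k\tanh\omega_k\ell$ and $\hat\omega_k\coth\omega_k\ell$, or $0$ and $1/\ell$ for the null mode. Thus
\[
\Lambda=\Lambda^N+\Xi,\qquad0\le\Xi\le\Lambda^D-\Lambda^N.
\]
Write the boundary values of $\chi$ as $(\rho_i+it_i)e+\psi_i'$, and regard $T^G$ as a function of these Cartesian coordinates $(t,y)$. The null modes are the $t_i$. On the $y$ variables,
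\begin{equation}\label{trace}
\delta_1:=\operatorname{tr}\big((\Lambda^N)^{-1}\Xi_{yy}\big)\le\sum_{\text{modes}}\sinh^{-2}(\omega_k\ell)\le C(W,b)\,Me^{-c(W,b)\ell},
\end{equation}
which tends to $0$ as $\ell\to\infty$.

Let $\prod_i\alpha(y_i)$ be the $L^2$-normalized multiple of $e^{-\Lambda^N(y)/2}$. Write $\int T^Gdt=c_0\tilde\alpha(y)$ with $\|\tilde\alpha\|_2=1$. The constant $c_0$ is a fixed multiple of $(\det\Xi_{tt})^{-1/4}$, so it is bounded below. The quadratic form of $\tilde\alpha$ lies between $\Lambda^N$ and $\Lambda^N+\Xi_{yy}$. Diagonalizing it gives $\|\tilde\alpha-\prod\alpha\|_2\le C\delta_1$ with an absolute constant.

For fixed $y$, the weight $T^G$ makes $t$ Gaussian, with covariance $\Xi_{tt}^{-1}$ and mean $-\Xi_{tt}^{-1}\Xi_{ty}y$. The covariance is bounded, by \eqref{coer}. Suppose that a linear function of $t$ has conditional variance $\varsigma^2$. Since $\Xi_{yt}\Xi_{tt}^{-1}\Xi_{ty}\le\Xi_{yy}$, its conditional mean is a centered Gaussian variable under $\tilde\alpha^2dy$, with variance at most $\delta_1\varsigma^2$.

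To bound $\varsigma^2$ for $H$, let $h$ be real with boundary values $t_ie$. Then $h/f=t_i/\sqrt\nu$ on the $i$th interface. Along a horizontal line through the cell, $f\ge\sigma(x_2)$. Apply the Cauchy--Schwarz inequality along each such line and then over the channels, and do the same for the vertical edges. This gives
\[
q_0(h)\ge\frac{M\nu}P(H_1^2+H_2^2).
\]
Hence $\varsigma^2\le P/(M\nu)\le1+s$ for $b$ and $\ell$ large. For $\ell$ large, \eqref{cellbounds} and \eqref{cellvar} therefore hold with $T^G$ in place of $\widetilde T$ and $\delta/2$ in place of $\delta$.

\emph{Step 4. Polar coordinates.} Now fix $\ell$. By the Cauchy--Schwarz inequality in $t$, it remains to show that, for every $m$,
\begin{equation}\label{polarconv}
\big\|(1+|t|)^m\big(\widetilde T(t,y)-T^G(t,y)\big)\big\|_2=o(1).
\end{equation}
In \eqref{polar} we have $|t_i|\le\pi|\langle e,\psi_i\rangle-\bar v|$. So \eqref{laplace} allows us to replace $\widetilde T$ by $\widetilde{T^G}$. By Gaussian tails we may also restrict to bounded $(t,\rho)$. There the Jacobian is $1+o(1)$. The Cartesian coordinates of the point \eqref{polar} are $t_i+o(1)$, $\rho_i+o(1)$ and $e^{i\theta_i}\psi_i'$, with $\theta_i=o(1)$.

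Take as a reference form $|t|^2+|\rho|^2$ plus the $\chi^2$-part of $\Lambda^N$, applied to both real components of $\psi'$. It is invariant under rotations of each $\psi_i'$. In coordinates where it is the identity, $\Lambda\ge c$ and $\Lambda-1$ has bounded Hilbert--Schmidt norm. Indeed, $\Xi$ has bounded trace in these coordinates. The $\chi^1$- and $\chi^2$-parts of $\Lambda^N$ differ by an operator of $L^2$ norm at most $2\ell$, as one sees by using the same extension in both. Finally, $\sum_k\hat\omega_k^{-2}\le C$.

Consequently, the rotations by $\theta_i$ and the shifts of $(t,\rho)$ change the quadratic form in $\psi'$ by $o(1)$ in Hilbert--Schmidt norm, and its linear term by $o(1)$ in norm. The corresponding Gaussian functions of $\psi'$ are then $o(1)$ apart in $L^2$, in any dimension. This proves \eqref{polarconv}.
\end{proof}

\section{The $\mathbb S^1$-valued problem}\label{s:noise}

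For each cell $u$ and each of its interfaces $i$, introduce an angle $A_{u,i}$ and replace $\psi_i$ by $e^{iA_{u,i}}\psi_i$ in the action of that cell. This is a gauge field as in Lemma \ref{ginibre}. Give the pair $(\phi,A)$ the law proportional to $e^{-S_f(\phi,A)}d\phi\,dA$.

Translate the domain by an integer vector so that $Q_0$ and $Q_0+x$ lie in the cores of two cells, which we call $0$ and $z$. This is possible since $Mb>P/2+2$. Use these squares as $Q$ in the two cells. Let $\vartheta_u$ be the argument of $\phi(Q)$ in the cell $u$, and set
\[
\theta_{u,i}=A_{u,i}+\arg\langle e,\psi_i\rangle-\vartheta_u\pmod{2\pi},\qquad\theta_{u,i}\in(-\pi,\pi].
\]
Change variables from $A$ to $\theta$. Each interface belongs to two cells, so the law of $(\theta,y)$ is proportional to $\prod_u\widetilde T_u\,d\theta\,dy$, with $j=1$ in \eqref{T}. Let $Z$ be its normalization. Let $\Pb$ and $Z'$ be the law and normalization obtained by taking $j=2$ in the cells $0$ and $z$. Conditioning on $A$ and applying Lemma \ref{ginibre}, we get
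\begin{equation}\label{bayes}
\big\langle\phi(Q_0)\overline{\phi(Q_0+x)}\big\rangle_\Omega\ge v^2\frac{Z'}Z\Big|\E e^{i(\vartheta_z-\vartheta_0-\Theta(A))}\Big|
\end{equation}
for every real function $\Theta$, provided that $\Omega$ contains the perforated domain.

Let $\E_0$ denote expectation for independent $y_i$ with density $\alpha^2$. For a set $\mathcal V$ of cells put
\[
Z_{\mathcal V}=\E_0\prod_{u\in\mathcal V}[1]_u,\qquad\mu_{\mathcal V}(g)=Z_{\mathcal V}^{-1}\E_0\Big[g\prod_{u\in\mathcal V}[1]_u\Big].
\]
When $\mathcal V$ consists of all cells, $\mu_{\mathcal V}$ is the law of $y$. Given $y$, the angles in different cells are independent. All these measures are invariant under $(\theta,y)\mapsto(-\theta,\bar y)$. In this section and the next, distances in $\Z^2$ are in the maximum norm.

\begin{lemma}\label{cluster}
If $\delta$ is below an absolute constant, the following hold with an absolute $C$. Let $u\notin\mathcal V$, and let $g$ be a function of the $y$ variables of $u$. Then
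\begin{equation}\label{clu}
\tfrac12\le Z_{\mathcal V\cup\{u\}}/Z_{\mathcal V}\le2,\qquad|\mu_{\mathcal V}(g)-\E_0g|\le C\delta\|g\|,\qquad|\Cov_{\mu_{\mathcal V}}(g,g')|\le Ce^{-3d}\|g\|\,\|g'\|.
\end{equation}
Here $g'$ is either a function of the variables of one cell outside $\mathcal V$ at distance $d\ge1$ from $u$, with the $L^2$ norm, or a function of the variables of all cells at distance at least $d$, with the supremum norm.
\end{lemma}

\begin{proof}
Write $[1]_u=1+R_u$. Replace $R_u$ by $\zeta_uR_u$, with complex $\zeta_u$ satisfying $|\zeta_u|\delta\le\delta_0$ for a small absolute $\delta_0$. Each variable belongs to two cells. By Finner's inequality \cite{Fin}, the $\E_0$-mean of a product of functions attached to distinct cells is therefore bounded by the product of their $L^2$ norms. Expanding the product gives, for $u\in\mathcal V$,
\[
Z_{\mathcal V}=Z_{\mathcal V\setminus\{u\}}+\sum_{X\ni u}\E_0\Big[\prod_{u'\in X}\zeta_{u'}R_{u'}\Big]Z_{\mathcal V\setminus X^+}.
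\]
Here $X\subset\mathcal V$ is connected, and $X^+$ is $X$ together with its neighbors. There are at most $C^k$ such sets of size $k$. Induction on $|\mathcal V|$ gives the first bound, for the moduli. The same expansion around $u$ gives the second bound.

Expanding around the supports also gives $|\Cov(g,g')|\le C^k\|g\|\|g'\|$ if $g$ and $g'$ together involve $k$ cells. The covariance vanishes unless the cells with $\zeta\neq0$ link the two supports. With a common $\zeta$, it thus has a zero of order at least $d-1$ at $\zeta=0$. The Schwarz lemma improves the bound at $\zeta=1$ by the factor $(\delta/\delta_0)^{d-1}$. In the first case $k=2$. In the second, the Markov property lets us first replace $g'$ by a conditional expectation that involves only $k\le Cd$ cells at distance $d$.
\end{proof}

For an edge $(u,u')$ of $\Z^2$ directed right or up, number its channels and put
\[
\xi_i=\theta_{u,i}-\theta_{u',i},\qquad\xi(u,u')=\xi_1+\frac1M\sum_i\{\xi_i-\xi_1\},
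\]
where $\{\cdot\}$ is the representative modulo $2\pi$ in $(-\pi,\pi]$. The differences $\xi_i-\xi_1$ are functions of $A$ modulo $2\pi$. Hence the $1$-form $\xi$ satisfies
\begin{equation}\label{obs}
\xi(u,u')=\bar A(u,u')+\vartheta_{u'}-\vartheta_u\pmod{2\pi},
\end{equation}
with $\bar A$ a function of $A$. In particular, $A$ determines the circulation $d\xi$ around each face modulo $2\pi$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $\ell^2$ product and norm of forms on $\Z^2$, and $d^*$ for the adjoint of $d$. We take $N$ so large that everything below takes place among cells with four neighbors. The required $N$ will not depend on $n$.

\begin{proposition}\label{noise}
For large $\beta$ the form $\xi$ has a symmetric law, $|\xi|\le3\pi$, and $\Pb(|\xi(e)|>\frac12)\le\beta^{-20}$ for each edge $e$. If $\Phi,\Psi$ are functions of $\xi$ on edge sets $\mathcal S,\mathcal S'$ at distance $d$, then
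\begin{equation}\label{mix}
|\Cov(\Phi,\Psi)|\le C|\mathcal S|e^{-d}\|\Phi\|_\infty\|\Psi\|_\infty.
\end{equation}
For every real $1$-form $w$,
\begin{equation}\label{variance}
\big(\E\langle\xi,w\rangle^2\big)^{1/2}\le\beta^{-1/2}\big((1+O(s))\|w\|+C\|\nabla w\|\big).
\end{equation}
\end{proposition}

\begin{proof}
Symmetry was noted above. By \eqref{cellbounds} and \eqref{clu}, $\E|\theta_{u,i}|^{100}\le C\beta^{-50}$, which gives the tail bound.

For \eqref{mix} we may assume that $d$ is large. Condition $\Phi$ and $\Psi$ on $y$. Then remove from $\mathcal V$, one at a time, the at most $Cd|\mathcal S|$ cells at distance $\lfloor d/2\rfloor$ from the cells adjacent to $\mathcal S$. Removing $u$ changes the mean of a function $g'$ by $\Cov([1]_u,g')/\mu([1]_u)$, computed without $u$. For $g'=\Phi$, $\Psi$ or $\Phi\Psi$ this is $O(e^{-3d/2})\|g'\|_\infty$. After all removals, $\Phi$ and $\Psi$ are independent.

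Next let $g_u$ be odd functions of the angles in the cells $u$. By symmetry $\mu_{\mathcal V}([g_u])=0$, so Lemma \ref{cluster} gives, with an absolute $C$,
\begin{equation}\label{sumvar}
\E\Big(\sum_ug_u\Big)^2\le(1+C\delta)\sum_u\|[g_u^2]\|+C\sum_u\|[g_u]\|^2.
\end{equation}
Let $\xi^0=M^{-1}\sum_i\xi_i$. The odd form $\xi-\xi^0$ is bounded, mixes as in \eqref{mix}, and is nonzero on an edge with probability at most $\beta^{-20}$. Its contribution to \eqref{variance} is $o(\beta^{-1/2})\|w\|$. Let $w_1(u)$ and $w_2(u)$ be the values of $w$ on the edges leaving $u$ to the right and upward. Then
\[
\langle\xi^0,w\rangle=v^{-1}\sum_u\big(w_1(u)H_{1,u}+w_2(u)H_{2,u}\big)+\text{remainder},
\]
where the remainder is a combination of side averages $\bar\theta$ with coefficients from $\nabla w$. Apply \eqref{sumvar} to the first sum using \eqref{cellvar}, and to the remainder using \eqref{cellbounds}.
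\end{proof}

\section{Removal of vortices}\label{s:vortex}

To use \eqref{obs} we need a real-valued lift of $d\xi$ modulo $2\pi$. The naive lift has errors in $2\pi\Z$ on a sparse set of faces, and these act as vortices. We cancel them scale by scale. Let $L_0=\beta^{1/5}$ and $L_{k+1}=L_k^{3/2}$.

\begin{lemma}\label{lift}
For large $\beta$ there are $2$-forms $F_k,m_k$ and $1$-forms $n_k$, $k\ge0$, such that
\begin{equation}\label{decomp}
F_k=d(\xi+n_k)+m_k.
\end{equation}
They are odd functions of $\xi$, and their values at a point depend only on $\xi$ within distance $L_k$. The form $F_k$ is a function of $d\xi$ modulo $2\pi$, while $m_k$ and $n_k$ take values in $2\pi\Z$. Moreover, $n_0=0$, $|F_k|,|m_k|\le L_k^7$, and
\begin{equation}\label{liftbounds}
\Pb(m_k(p)\neq0)\le L_k^{-50},\quad\Pb(n_{k+1}(e)\neq n_k(e))\le L_k^{-45},\quad\E\langle n_{k+1}-n_k,w\rangle^2\le L_k^{-8}\|w\|^2.
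\end{equation}
\end{lemma}

\begin{proof}
Take $F_0=\{d\xi\}$ and $m_0=F_0-d\xi$. Ties have probability zero, and $\Pb(m_0(p)\neq0)\le4\beta^{-20}$. Suppose that level $k$ has been constructed, and write $L=L_k$. Let $J$ be the largest odd integer with $40\cdot8^J\le L^{1/2}$, and put $r=2\cdot8^JL\le L_{k+1}/20$. Note that $J\ge\frac15\log L$.

\emph{Tests.} For a face $p$ and $1\le j\le J$, let $h_{p,j}$ be $1$ within distance $8^jL$ of $p$, $0$ beyond distance $2\cdot8^jL$, and linear in the distance in between. Then $\|d^*h_{p,j}\|\le C$ and
\[
\langle F_k,h_{p,j}\rangle=\langle m_k,h_{p,j}\rangle+\langle\xi+n_k,d^*h_{p,j}\rangle.
\]
Call $p$ \emph{accurate} if the last term exceeds $1$ in modulus for at most $J/3$ indices $j$. By \eqref{variance} and \eqref{liftbounds} at the lower levels, each of these events has probability at most $C/\beta$. They depend on annuli at mutual distance at least $L$. By \eqref{mix},
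\begin{equation}\label{inacc}
\Pb(p\text{ is not accurate})\le2^J\big((C/\beta)^{J/3}+CJL^3e^{-L}\big)\le L^{-100}.
\end{equation}

\emph{Correction.} Let $c^0(p)$ be the median of the numbers $\langle F_k,h_{p,j}\rangle$, rounded to $2\pi\Z$ with ties toward zero. Put $c(p)=c^0(p)$ if $p$ is the lexicographically first maximizer of $|c^0|$ in the ball $B(p,3r)$, and $c(p)=0$ otherwise. Set $F_{k+1}=F_k-c$ and $\tilde m=m_k-c$.

An \emph{island} is a subset of the support of $\tilde m$ that has diameter at most $3r$, is at distance more than $3r$ from the rest of the support, and carries total charge zero. In each island, transport all charges to its first face along dual paths, first horizontally and then vertically. This gives a $2\pi\Z$-valued form $\Delta$ such that $d\Delta$ is the restriction of $\tilde m$ to the islands. Put $n_{k+1}=n_k+\Delta$ and $m_{k+1}=\tilde m-d\Delta$.

Then \eqref{decomp} holds at level $k+1$. The new forms are odd and have range at most $20r$. Since $|c|\le CL^{10}$, the bounds on $|F_{k+1}|$ and $|m_{k+1}|$ hold, and $|\Delta|\le CL^{27/2}$.

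\emph{Remaining vortices.} Suppose that all faces of $B(p,6r)$ are accurate, and that $\Sigma=\operatorname{supp}m_k\cap B(p,7r)$ has diameter at most $4L$. We claim that $m_{k+1}(p)=0$. Let $\kappa$ be the total charge of $\Sigma$. For $p'\in B(p,6r)$, all but at most one of the numbers $\langle m_k,h_{p',j}\rangle$ equal $0$ or $\kappa$. By accuracy, $c^0(p')$ lies between $0$ and $\kappa$. It equals $\kappa$ on $\Sigma$, and it vanishes outside the $r$-neighborhood $\Sigma'$ of $\Sigma$.

If $\tilde m(p)=0$ there is nothing to prove. Otherwise $p\in\Sigma'$, and $\Sigma'$ has diameter at most $3r$. In $B(p,6r)$ the form $c$ is therefore a single charge $\kappa$ placed in $\Sigma'$, or zero if $\kappa=0$. So $p$ belongs to an island, which proves the claim. By \eqref{inacc} and \eqref{mix},
\[
\Pb(m_{k+1}(p)\neq0)\le Cr^2L^{-100}+Cr^4\big(L^{-100}+L^2e^{-L}\big)\le L^{-75}=L_{k+1}^{-50}.
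\]

\emph{Size of the correction.} If $\Delta(e)\neq0$, then within distance $5r$ of $e$ there is an inaccurate face or a face with $m_k\neq0$. This has probability at most $Cr^2L^{-50}\le L^{-45}$. Hence $\E\Delta(e)^2\le CL^{-18}$. Since $\Delta$ is odd and has range $L_{k+1}$, \eqref{mix} gives $\sum_{e'}|\E\Delta(e)\Delta(e')|\le CL^{-15}$. The last bound in \eqref{liftbounds} follows.
\end{proof}

\section{Proof of Theorem \ref{main}: lower bound}\label{s:lower}

\begin{proof}
Let $\gamma$ be the integer $1$-form of a lattice path from $0$ to $z$ that stays close to the straight segment. Choose a bounded function $H$ on faces, supported within distance $C|z|$ of the origin, with a unit jump across $\gamma$. Within distance $|z|/4$ of each endpoint, let $H$ be the polar angle divided by $2\pi$, with the appropriate sign. Elsewhere let its slope be at most $C/|z|$ away from the jump. Put $w=\gamma-d^*H$, with the orientation that cancels the jump.

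Let $\rho$ be $1$ plus the Euclidean distance to $\{0,z\}$. Then $|w|\le C/\rho$, and near the endpoints $w_1^2+w_2^2=(2\pi\rho)^{-2}+O(\rho^{-3})$ and $|\nabla w|\le C\rho^{-2}$.

Take the first $k$ with $L_k\ge|z|$, and set $\Theta(A)=\langle F_k,H\rangle-\langle\bar A,\gamma\rangle$ and $\eta=\xi+n_k$. By \eqref{obs} and \eqref{decomp},
\begin{equation}\label{error}
\vartheta_z-\vartheta_0-\Theta=\langle\eta,w\rangle-\langle m_k,H\rangle\pmod{2\pi}.
\end{equation}
The last term vanishes except with probability $C|z|^{-48}$. It remains to bound $|\E e^{i\langle\eta,w\rangle}|$ from below.

We use two properties of $\eta$. First, it satisfies \eqref{variance}, because $\sum_lL_l^{-4}=o(\beta^{-1/2})$. Second, if $R\ge\beta$, and $\Phi$ and $\Psi$ are functions of $\eta$ on $\{\rho\le R\}$ and $\{\rho\ge2R\}$ respectively, then
\begin{equation}\label{mix2}
|\Cov(\Phi,\Psi)|\le R^{-20}\|\Phi\|_\infty\|\Psi\|_\infty.
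\end{equation}
To see this, replace $n_k(e)$ by $n_l(e)$, where $l\le k$ is the largest index with $L_l\le\max(\rho(e),R)/16$. By \eqref{liftbounds} this changes the configuration with probability at most $C\sum_e\max(\rho(e),R)^{-30}\le CR^{-28}$. After the replacement, \eqref{mix} applies with $d\ge cR$.

Let $w^j$ be the restriction of $w$ to $\beta^j\le\rho<\beta^{j+1}$. It vanishes for $j>j_*=\log|z|/\log\beta+O(1)$, and $\|w^j\|^2\le\frac1\pi\log\beta+C$, $\|\nabla w^j\|\le C$. Put $X_j=\langle\eta,w^j\rangle$ and $D_j=e^{iX_j}-1$. By \eqref{variance} and symmetry, for large $\beta$,
\begin{equation}\label{one}
\E|D_j|^2\le\E X_j^2\le\tau^2:=(1+O(s))\frac{\log\beta}{\pi\beta},\qquad|\E D_j|\le\frac{\tau^2}2.
\end{equation}
The part of $X_j$ coming from $\rho<2\beta^j$ has $L^2$ norm at most $C\beta^{-1/2}=o(\tau)$. Removing it and using \eqref{mix2} and \eqref{one}, we get
\begin{equation}\label{two}
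|\E D_{j-1}D_j|=o(\tau^2).
\end{equation}
If a set $I$ contains no two consecutive indices, then $\E\prod_{i\in I}|D_i|^2\le(2\tau^2)^{|I|}$. This follows by induction: by \eqref{mix2}, splitting off the largest index costs at most $4^{|I|}\beta^{-10|I|}$. Separating even and odd indices by the Cauchy--Schwarz inequality gives
\begin{equation}\label{many}
\E|D_a\cdots D_j|\le(2\tau)^{j-a+1}.
\end{equation}

Let $\Pi_j=\prod_{i\le j}e^{iX_i}$, with $\Pi_{-1}=\Pi_{-2}=1$, and let $e_j=\E\Pi_j$. Iterating $\Pi_j=\Pi_{j-1}+D_j\Pi_{j-1}$ gives
\[
\Pi_j-\Pi_{j-1}=\sum_{a=0}^jD_a\cdots D_j\,\Pi_{a-2}.
\]
The covariance of $D_a\cdots D_j$ and $\Pi_{a-2}$ vanishes for $a\le1$. For $a\ge2$, \eqref{many} and \eqref{mix2} bound it by
\[
\min\big(2(2\tau)^{j-a+1},\ 2^{j-a+1}\beta^{-20(a-1)}\big)\le2(2\tau)^{j/2}.
\]
Therefore
\[
\Big|e_j-e_{j-1}-\sum_{a=0}^j\E[D_a\cdots D_j]\,e_{a-2}\Big|\le2j(2\tau)^{j/2}.
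\]
Suppose inductively that $|e_i/e_{i-1}-1|\le\tau^{1/4}$ for all $i<j$. Then $|e_{j-1}|\ge2^{-j}$ and $|e_{a-2}|\le2^{j-a+1}|e_{j-1}|$, while $e_{j-2}/e_{j-1}=1+o(1)$. Use \eqref{one} for $a=j$, \eqref{two} for $a=j-1$, and \eqref{many} for the other terms. This gives
\[
|e_j/e_{j-1}-1|\le(1+o(1))\frac{\tau^2}2+2j(8\tau)^{j/2},
\]
which closes the induction. The last term is summable in $j$. Multiplying over $j\le j_*$, we obtain
\[
\big|\E e^{i\langle\eta,w\rangle}\big|\ge c\exp\Big(-(1+o(1))\frac{\tau^2}2\,\frac{\log|z|}{\log\beta}\Big)\ge c\,|z|^{-\frac{1+O(s)}{2\pi\beta}}.
\]

Finally, $Z'/Z\ge1/16$. Indeed, the constants $c_0$ are the same for $j=1$ and $j=2$ in \eqref{T}, and \eqref{clu} compares each partition function with the one in which the cells $0$ and $z$ are omitted. Since $|z|$ is comparable to $|x|$, \eqref{bayes} and \eqref{error} give the lower bound in \eqref{mainbound} for large $|x|$.
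\end{proof}

\appendix
\section{Appendix. Comparison inequality}

\begin{proof}[Proof of Lemma \ref{ginibre}]
For the remaining sites, setting $\phi=0$ at a site is equivalent to deleting its couplings. Take independent fields $\phi=re^{i\theta}$ and $\phi'=r'e^{i\theta'}$ from the original and the modified measure. For sites $x,y$ and an angle $A$, consider
\begin{equation}\label{gen}
r_xr_y\cos(\theta_x-\theta_y)\pm r_x'r_y'\cos(\theta_x'-\theta_y'+A),\qquad r_x^2-r_x'^2.
\end{equation}
The joint law is a product measure, uniform in the angles and symmetric under each exchange $r_x\leftrightarrow r_x'$, times the exponential of a nonnegative combination of the functions \eqref{gen}. The difference $\langle\phi_x\bar\phi_y\rangle-\mathrm{Re}(e^{iA}\langle\phi_x\bar\phi_y\rangle')$ is the mean of one more such function. After expanding the exponential, it suffices to show that every product of the functions \eqref{gen} has a nonnegative integral against the product measure.

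The identity $ab\pm a'b'=\frac12(a+a')(b\pm b')+\frac12(a-a')(b\mp b')$ separates radii from angles. The radial factors are polynomials in $r_x\pm r_x'$ with nonnegative coefficients, so their integrals are nonnegative by symmetry. For the angles, substitute $\theta=\alpha-\alpha'$ and $\theta'=\alpha+\alpha'$. Each sum or difference of cosines becomes $2g(\alpha)g(\alpha')$, where $g(\alpha)$ is the cosine or the sine of $\alpha_x-\alpha_y+A/2$. The angular integral is therefore a square. Since $A$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
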